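\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\D{{\mathcal D}}
\def\HH{{\mathcal H}}
\def\OO{{\mathcal O}}
\def\PP{{\mathcal P}}
\def\Y{{\mathcal Y}}
\def\h{{\mathfrak h}}
\def\sln{{\mathfrak{sl}_n}}
\def\SL{\mathrm{SL}}
\def\SO{\mathrm{SO}}
\def\Sp{\mathrm{Sp}}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\begin{document}
\title{Rigidity using Hecke operators at a single place,\\ and quantum unique ergodicity for $\SL_n(\Z)$}
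\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n\ge2$, and let $\mu$ be a weak-$*$ limit of measures $|\phi_i|^2dx$ on $\SL_n(\Z)\backslash\SL_n(\R)$, where the $\phi_i$ are eigenfunctions of the Hecke operators at one prime. We prove that if $\mu$ is invariant under a single non-trivial positive diagonal matrix, regular or not, then $\mu$ is a multiple of Haar measure. We also prove that Hecke--Maass forms lose no mass in the cusp. Together these results establish the arithmetic quantum unique ergodicity conjecture for $\SL_n(\Z)$, for every $n$ and with no condition on the spectral parameters. For lattices coming from division algebras of arbitrary degree, one prime suffices.
\end{abstract}

\section{Introduction}
The Quantum Unique Ergodicity conjecture of Rudnick and Sarnak \cite{RS} predicts that the mass of a Laplace eigenfunction on a compact negatively curved manifold equidistributes as the eigenvalue grows. Its arithmetic version concerns congruence locally symmetric spaces of any rank. There one considers \emph{Hecke--Maass forms}, the square-integrable joint eigenfunctions of the invariant differential operators and of all Hecke operators. The basic example is
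$$
Y=X/\SO(n),\qquad X=\SL_n(\Z)\backslash\SL_n(\R).
$$
We write $dx$ and $dy$ for the uniform probability measures on $X$ and $Y$, and $A<\SL_n(\R)$ for the group of positive diagonal matrices.

For $n=2$, Lindenstrauss \cite{Lin} showed that every limit measure is proportional to $dy$, using the entropy bound of \cite{BrL}. Soundararajan \cite{Sound} then ruled out escape of mass. Brooks and Lindenstrauss \cite{BL} showed that on compact arithmetic surfaces one Hecke operator is enough.

For $n\ge3$, Silberman and Venkatesh \cite{SV2,SV} lifted limit measures to $A$-invariant measures on $X$ and proved positive entropy. Shem-Tov \cite[Theorem 1.1]{ST} obtained positive entropy from a single prime: if an $A$-invariant measure is a limit of eigenfunctions of the Hecke algebra at $p$, then every regular $a\in A$ has positive entropy on almost every ergodic component. Combined with the measure classification of Einsiedler, Katok and Lindenstrauss \cite{EKL}, these results give equidistribution subject to three restrictions. First, $n$ has to be prime, because of intermediate homogeneous measures. Second, the spectral parameters have to be \emph{non-degenerate}, meaning that their directions stay away from the walls of the Weyl chamber. Otherwise the lift is only known to be invariant under a subgroup of $A$ \cite{Sil}. Third, escape of mass is not excluded. (Without Hecke operators, a Haar component is known to exist on certain compact quotients \cite{AS}.)

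In this paper we remove all three restrictions. Fix $n\ge2$ and a prime $p$. Our main result replaces the conclusion of \cite[Theorem 1.1]{ST} by equality with Haar measure, and requires invariance under only one element.

\begin{thm}\label{main}
Let $\phi_i\in L^2(X)$ be normalized eigenfunctions of the Hecke algebra at $p$, and let $\mu$ be a weak-$*$ limit of the measures $|\phi_i|^2dx$. If $\mu$ is invariant under some $a\in A\setminus\{1\}$, then $\mu$ is a multiple of $dx$.
\end{thm}

As in \cite{ST}, it is enough to use the Hecke algebra of $\SL_n(\Q_p)$. Theorem \ref{main} solves, for $\SL_n(\Z)$, the problem posed by Silberman in \cite[\S1.3]{Sil}. It has the following consequence, in which the Laplacian is the only differential operator.

\begin{thm}\label{que1}
Let $\phi_i\in L^2(Y)$ be normalized joint eigenfunctions of the Laplacian and of the Hecke algebra at $p$, with Laplace eigenvalues tending to infinity. Then every weak-$*$ limit of $|\phi_i|^2dy$ is a multiple of $dy$.
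\end{thm}

To control the cusp we use all primes. View $X$ as the space of unimodular lattices, and let $X(\epsilon)$ be the set of lattices having a non-zero vector of length at most $\epsilon$.

\begin{thm}\label{escape}
Let $q>2$. There are $C,c>0$, depending only on $n$ and $q$, such that every $\phi\in L^q(X)$ with $\norm{\phi}_2=1$ which is an eigenfunction of all Hecke operators satisfies
$$
\int_{X(\epsilon)}|\phi|^2dx\le C\epsilon^c\qquad(\epsilon>0).
$$
\end{thm}

The constants do not depend on $\norm{\phi}_q$, and no bound towards the Ramanujan conjecture is used. The last two theorems give the full conjecture.

\begin{thm}\label{que2}
Let $n\ge2$, and let $\phi_i\in L^2(Y)$ be normalized Hecke--Maass forms with Laplace eigenvalues tending to infinity. Then $|\phi_i|^2dy\to dy$ in the weak-$*$ topology.
\end{thm}

For compact quotients a single prime gives everything. The next result was known for prime degree, under $A$-invariance and non-degeneracy respectively \cite[Theorems 1.3 and 1.4]{ST}.

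\begin{thm}\label{division}
Let $D$ be a central division algebra over $\Q$ of any degree $n\ge2$, split over $\R$ and $\Q_p$, and let $\OO^1$ be the norm one group of a maximal order. Theorems \ref{main} and \ref{que1} hold with $\OO^1$ in place of $\SL_n(\Z)$, and the limits equal $dx$ and $dy$.
\end{thm}

We do not know whether mass can escape in Theorem \ref{que1}, even for $n=2$.

The proof of Theorem \ref{main} does not use the measure classifications of \cite{Lin,EKL}. We show that a singular limit has positive entropy \emph{relative to any Hecke-invariant factor}. Leafwise measures form such a factor, as observed in \cite{Lin}. This produces unipotent invariance, in the manner of Rudolph \cite{Ru} and Katok--Spatzier \cite{KS}, and Ratner's theorem then applies.

Both the entropy bound and the exclusion of intermediate measures come from a local statement: certain induced representations of $\GL_n(\Q_p)$ contain no Hecke eigenvector. The principle that such representations govern concentration of eigenfunctions is formulated in \cite[\S1.3]{SV}, and we apply it in the style of Zimmer's algebraic hull \cite{Zi}. For amplification arguments excluding intermediate measures on hyperbolic manifolds, see \cite{STS,dFS}. Theorem \ref{escape} is proved by a convex weight argument of Carleman type. As in \cite{Sound}, the primes used grow with the height in the cusp.

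\section{Background on Hecke operators}
\paragraph{Notation.}
Put $G=\PGL_n(\R)$, $\Gamma=\PGL_n(\Z)$, $G_p=\PGL_n(\Q_p)$ and $\Gamma_p=\PGL_n(\Z[\frac1p])$. Let $K_p$ denote $\GL_n(\Z_p)$ or its image in $G_p$. Then
$$
X=\Gamma\backslash G=\tilde X/K_p,\qquad \tilde X=\Gamma_p\backslash G\times G_p .
$$
The point $\Gamma g$ is the lattice $g^{-1}\Z^n$, scaled to covolume one. Its \emph{Hecke orbit} is the image of $\Gamma_pg$ in $X$. A set or function is \emph{Hecke-invariant} if it is a union of Hecke orbits, or constant on them. Groups act on functions by right translation, and $\Ind$ denotes unitary induction.

\subsection{The Satake isomorphism}
We follow \cite[III.2 and V]{M}. The Hecke algebra of $\GL_n(\Q_p)$ is the algebra of symmetric Laurent polynomials in $\zeta=(\zeta_1,\dots,\zeta_n)$. Put $Q_\zeta(T)=\prod_i(1-\zeta_iT)$, and define $e_j$, $h_N$ and $q_N$ by
\begin{equation}\label{gen}
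Q_\zeta(T)=\sum_j(-1)^je_jT^j,\qquad
\frac1{Q_\zeta(T)}=\sum_Nh_NT^N,\qquad
\frac{Q_\zeta(T/p)}{Q_\zeta(T)}=\sum_Nq_NT^N.
\end{equation}
The operator $h_N$ is $p^{-N(n-1)/2}$ times the sum over all sublattices of index $p^N$. There are at most $4p^{N(n-1)}$ of these. For $N\ge1$, $q_N$ is $(1-\frac1p)p^{-N(n-1)/2}$ times the sum over those with cyclic quotient. The last series in \eqref{gen} has a pole at $1/\zeta_i$ whenever $|\zeta_i|$ is maximal.

In a unitary representation the Hecke algebra acts on the $K_p$-fixed vectors by commuting normal operators. Each point of their joint spectrum is a multiset stable under $\zeta_i\mapsto1/\bar\zeta_i$, and has product $1$ if the center acts trivially. An \emph{eigenvector} will mean a non-zero $K_p$-fixed joint eigenvector. We call a representation \emph{diffuse} if it has none.

\subsection{Maximal parabolic subgroups}
Let $0<k<n$, and let $P=MU<\GL_n(\Q_p)$ be the stabilizer of $W=\Q_p^k$. Thus $M=\GL_k\times\GL_{n-k}$, and $U$ consists of the matrices $u_B=\left(\begin{smallmatrix}1&B\\0&1\end{smallmatrix}\right)$.

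Let $\rho$ be a unitary representation of $P$. The Hecke algebras of the two factors of $M$ act on $\rho^{M\cap K_p}$. We call their variables $z$ and $w$. Let $E$ be the projection onto the vectors fixed by $U\cap K_p$. Evaluation at $1$ identifies the $K_p$-fixed vectors of $\Ind_P^{\GL_n}\rho$ with $\rho^{P\cap K_p}$, so that $h_N(\zeta)$ acts on the latter space.

The characters of $U$ are $u_B\mapsto\psi(\tr\xi B)$, where $\xi\in\mathrm{Hom}(\Q_p^k,\Q_p^{n-k})$ and $\psi$ has kernel $\Z_p$. Hence $\rho|_U$ has a spectral measure in the variable $\xi$. The projection $E$ corresponds to the set of integral $\xi$, and $b\in\GL_k(\Q_p)$ moves spectral supports by $\xi\mapsto\xi b^{-1}$.

The first part of the next lemma is a form of the classical factorization of the Hecke polynomial over a parabolic subgroup (see \cite{Gr}).

\begin{lem}\label{factor}
Let $f\in\rho^{P\cap K_p}$.
\begin{enumerate}[(i)]
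\item Each $e_j(w)$ preserves $\rho^{P\cap K_p}$, and
$Eh_N(z)f=\sum_j(-1)^je_j(w)h_{N-j}(\zeta)f$.
\item $\norm{(1-E)h_N(z)f}^2\le4\sum_{i<N}\norm{Eh_i(z)f}^2$.
\item If $U$ acts trivially and $f$ is an eigenvector for $\GL_n(\Q_p)$, then $f$ generates a finite-dimensional module over the Hecke algebra of $M$.
\end{enumerate}
\end{lem}

\begin{proof}
The sublattices of $\Z_p^n$ are the images of $\Z_p^n$ under the matrices
$$
\begin{pmatrix}b_1&B\\0&b_2\end{pmatrix}=\diag(1,b_2)\,u_B\,\diag(b_1,1).
$$
Here $b_1,b_2$ represent sublattices of $\Z_p^k$ and $\Z_p^{n-k}$, say of indices $p^i$ and $p^j$, and $B$ runs over the $p^{i(n-k)}$ integral matrices modulo left multiples by $b_1$. The sum over $B$ acts on $\rho(b_1)f$ as $p^{i(n-k)}E$. The square root of the modulus character at this matrix is $p^{(jk-i(n-k))/2}$. Collecting powers of $p$ gives
$$
h_N(\zeta)f=\sum_{i+j=N}h_j(w)Eh_i(z)f.
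$$
An integral $b_2$ preserves the range of $E$, hence so do $h_j(w)$ and $e_j(w)$. Multiplying the generating series by $Q_w(T)$ proves (i). If $U$ acts trivially, the formula says that $\zeta=(z,w)$. The Hecke algebra of $M$ is a finite module over that of $\GL_n$, which proves (iii).

For (ii), let $\Pi_L$ be the spectral projection onto the set of $\xi$ with $\Z_p^k\cap\xi^{-1}(\Z_p^{n-k})=L$. Then $1-E=\sum\Pi_L$, summed over the proper sublattices $L$ of $\Z_p^k$. Let $L=b\Z_p^k$ have index $p^i$. We have $\Pi_L\rho(b_1)f=0$ unless $b_1\Z_p^k\subset L$. Hence $\Pi_Lh_N(z)f=0$ for $i>N$, and otherwise
$$
\Pi_Lh_N(z)f=p^{-i(k-1)/2}\,\Pi_L\rho(b)h_{N-i}(z)f.
$$
Since $\Pi_L\le\rho(b)E\rho(b)^{-1}$, this has norm at most $p^{-i(k-1)/2}\norm{Eh_{N-i}(z)f}$. Now square and sum over the at most $4p^{i(k-1)}$ lattices of each index $p^i$, $1\le i\le N$.
\end{proof}

\subsection{Hecke measures}
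\begin{defin}
A \emph{Hecke system} is a triple $(\HH,\pi,v)$. Here $\HH$ is a separable unitary representation of $G_p$, $\pi$ is a non-degenerate representation of $C_0(\tilde X)$ on $\HH$ with $b\pi(\varphi)b^{-1}=\pi(b\varphi)$ for $b\in G_p$, and $v$ is a finite sum of eigenvectors. The measure $\varphi\mapsto\ip{\pi(\varphi)v,v}$ on $X$ is called a \emph{Hecke measure}.
\end{defin}

\begin{lem}\label{limit}
Let $\phi_i$ be normalized eigenfunctions of the Hecke algebra of $\SL_n(\Q_p)$. Every weak-$*$ limit of $|\phi_i|^2dx$ is a Hecke measure.
\end{lem}

\begin{proof}
Pass to a convergent subsequence, and let $\phi$ be the class of $(\phi_i)$ in an ultrapower of $L^2(\tilde X)$. Both $G_p$ and $C_0(\tilde X)$ act on this space. The eigenvalues of each Hecke operator are bounded, so $\phi$ is a joint eigenvector for the Hecke algebra of $\SL_n(\Q_p)$. The Hecke algebra of $G_p$ is a finite module over this one, so $\phi$ is a finite sum of eigenvectors.

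Let $\HH$ be the closed span of the vectors $\varphi\cdot b\phi$, for $\varphi\in C_0(\tilde X)$ and $b\in G_p$. It is separable, and $G_p$ acts on it continuously. Take $v$ to be the projection of $\phi$ to $\HH$. This projection commutes with both actions, so the resulting measure is the given limit.
\end{proof}

Right translates of a Hecke measure by $G$ are Hecke measures. So are its restrictions to Hecke-invariant Borel sets, since the corresponding spectral projections of $\pi$ commute with $G_p$. More generally, an abelian von Neumann algebra commuting with $G_p$ and $\pi$ decomposes a Hecke system as a direct integral of Hecke systems. Its measure is then the integral of their measures.

Let $T_1,T_2,\dots$ be the averaging operators of all the $K_p$-double cosets in $G_p$. The \emph{saturation} of a measure $\mu$ on $X$ is $\nu=\sum_j2^{-j}T_j\mu$. It agrees with $\mu$ on Hecke-invariant sets, and its lift $\tilde\nu$ to $G$ is quasi-invariant under $\Gamma_p$. If $\mu$ is $a$-invariant, or \emph{singular} (always with respect to $dx$), then so is $\nu$.

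\section{The non-concentration lemma}\label{sec-spec}
\subsection{Statement of results}
\begin{prop}\label{diffuse}
The following representations are diffuse.
\begin{enumerate}[(a)]
\item $\Ind_P^{\GL_n}\rho$, where $P=MU$ is a maximal parabolic subgroup and $\rho$ is a unitary representation of $P$ with no non-zero $U$-fixed vector.
\item $\Ind_H^{G_p}\rho$, where $H$ is a proper Zariski closed subgroup of $G_p$ preserving no proper non-zero subspace of $\Q_p^n$, and $\rho$ is any unitary representation of $H$.
\end{enumerate}
\end{prop}

Let $\Y$ be the compact $G_p$-space of all proper non-zero subspaces of $\sln(\Q_p)$. We use Proposition \ref{diffuse} only through the following consequence, in which measures carry the total variation norm.

\begin{prop}\label{noeq}
Let $\nu$ be the saturation of a singular Hecke measure. For $j\ge1$ let $g\mapsto m^j_g$ be a Borel map from $G$ to the positive measures of mass at most $1$ on $\Y$. Suppose that for each $\gamma\in\Gamma_p$,
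$$
\norm{m^j_{\gamma g}-\gamma m^j_g}\to0\qquad(j\to\infty),
$$
uniformly outside a $\tilde\nu$-null set. Then $\int_F\norm{m^j_g}\,d\tilde\nu(g)\to0$, where $F$ is a fundamental domain for $\Gamma$. In particular, there is no $\Gamma_p$-equivariant Borel map to $\Y$ from an invariant set of positive $\tilde\nu$-measure.
\end{prop}

\subsection{Parabolic subgroups}
\begin{proof}[Proof of Proposition \ref{diffuse}(a)]
We use induction on $k$, for all $n$ at once. The rank of $\xi$ is $P$-invariant, so we may assume that it has a constant value $r\ge1$.

Suppose first that $r=k$, and let $f\in\rho^{P\cap K_p}$ be an eigenvector with parameter $\alpha$. Let $\val\xi$ be the least valuation of a $k\times k$ minor of $\xi$. It is finite, and non-negative for integral $\xi$. The operator $h_N(z)$ lowers it by $N$, and $h_N(z)^*$ raises it by $N$.

Let $f'\in\rho^{P\cap K_p}$ have spectral support in $\{\val\xi\le d\}$ for some $d$. Such vectors are dense. We have $Eh_N(z)f'=0$ for $N>d$. By normality and Lemma \ref{factor}(ii), $\norm{h_N(z)^*f'}=\norm{h_N(z)f'}$ is bounded. Since $h_N(z)^*f'$ is supported in $\{\val\xi\ge N\}$,
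$$
\ip{Eh_N(z)f,f'}=\ip{f,h_N(z)^*f'}\to0 .
$$
By Lemma \ref{factor}(i), these numbers are the Taylor coefficients of the rational function $\ip{Q_w(T)f,f'}/Q_\alpha(T)$. It therefore has no pole in $|T|\le1$. By density, the vector-valued polynomial $Q_w(T)f$ vanishes at each zero of $Q_\alpha$ in this disc, to at least the same order. The same then holds for the scalar polynomial $Q_w(T)$, for almost every $w$ with respect to the spectral measure of $f$. The zeros of both $Q_w$ and $Q_\alpha$ are symmetric under $T\mapsto1/\bar T$. Hence $Q_\alpha$ divides $Q_w$, which is impossible since their degrees are $n$ and $n-k$.

Now suppose that $r<k$. Fix $W'\subset W$ of dimension $k-r$, with stabilizer $P'=M'U'$. Mackey's imprimitivity theorem, applied to $\xi\mapsto\ker\xi$, gives $\rho=\Ind_{P\cap P'}^P\rho_1$, where $\rho_1$ has no $U$-fixed vector. Thus
$$
\Ind_P^{\GL_n}\rho=\Ind_{P'}^{\GL_n}\rho',\qquad\rho'=\Ind_{P\cap P'}^{P'}\rho_1 .
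$$
Split $\rho_1$ into its $U'$-fixed part and the complement. For the complement, $\rho'$ has no $U'$-fixed vector, and induction applies because $k-r<k$.

For the fixed part, $\rho'$ is trivial on $U'$. Its restriction to $\GL(\Q_p^n/W')$ is induced from the stabilizer of $W/W'$. The unipotent radical of this stabilizer is the image of $U$, so it has no fixed vector in $\rho_1$. Since $r<k$, the restriction is diffuse by induction. By Lemma \ref{factor}(iii), so is $\Ind_{P'}^{\GL_n}\rho'$.
\end{proof}

\subsection{Irreducible subgroups}
\begin{lem}\label{criterion}
Let $\HH$ be a unitary representation of $G_p$, and let $\D\subset\HH^{K_p}$ be a dense subspace stable under the Hecke algebra. Suppose that for all $F,F'\in\D$ the sequence $\norm{q_NF}$ grows at most polynomially, and $\ip{q_NF,F'}\to0$. Then $\HH$ is diffuse.
\end{lem}

\begin{proof}
It suffices to show that the spectral measure $\omega$ of each $F\in\D$ has no atoms. By the first hypothesis, $\sum q_N(\zeta)T^N$ converges in $|T|<1$ for $\omega$-almost every $\zeta$. Thus $\max|\zeta_i|\le1$, and since the product is $1$, all $|\zeta_i|=1$.

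Let $\Delta(\zeta)$ be the resultant of $Q_\zeta(T)$ and $Q_\zeta(T/p)$. It does not vanish at such $\zeta$. Write $\Delta=B_1(T)Q_\zeta(T/p)+B_2(T)Q_\zeta(T)$, where $B_1,B_2$ are polynomials over the Hecke algebra. The power sums $s_N=\sum_i\zeta_i^N$, $N\ge1$, have generating series $-TQ_\zeta'/Q_\zeta$. It follows that $\Delta s_N=\sum_jb_jq_{N-j}$ for large $N$, with finitely many fixed Hecke operators $b_j$. Therefore
$$
\int s_N|\Delta|^2d\omega=\sum_j\ip{q_{N-j}b_jF,\Delta F}\to0 .
$$
These are the Fourier coefficients of the positive measure $\int\sum_i\delta_{\zeta_i}|\Delta|^2d\omega$ on the circle. By Wiener's lemma it has no atoms, and so neither does $\omega$.
\end{proof}

Put $t=\diag(p,1,\dots,1,p^{-1})$. We need three published results.
\begin{enumerate}[(R1)]
\item (Kostant; see \cite[Theorems 1.1 and 1.2]{Ka}.) Over an algebraically closed field of characteristic zero, let $\h\subset\sln$ be semisimple and irreducible. If $\h$ contains $\diag(n-1,-1,\dots,-1)$, then $\h=\sln$. If it contains $\diag(1,0,\dots,0,-1)$, then it is $\sln$, $\mathfrak{so}_n$ or $\mathfrak{sp}_n$.
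\item (Oh \cite[Theorem 1.1]{Oh}, applied to a long root.) Let $n\ge4$ be even, and choose the symplectic form so that $t\in\Sp_n(\Q_p)$. In a unitary representation of $\Sp_n(\Q_p)$ with no non-zero fixed vector, smooth vectors satisfy $|\ip{t^iu,u'}|\ll_{u,u'}(1+i)p^{-i}$ for $i\ge0$.
\item (Heumos--Rallis \cite{HR}.) For even $n$, an irreducible generic representation of $\GL_n(\Q_p)$ has no non-zero $\Sp_n(\Q_p)$-invariant functional.
\end{enumerate}

Let $H$ be as in Proposition \ref{diffuse}(b), with Lie algebra $\h\subsetneq\sln$. We call $H$ \emph{symplectic} if $\h$ becomes $\mathfrak{sp}_n$ over $\bar\Q_p$. In that case $n\ge4$, and the invariant form can be taken over $\Q_p$. After conjugation, $H$ then contains the image of the group in (R2) as a normal subgroup of finite index.

\begin{lem}\label{count}
Fix $g,g'\in G_p$. Let $H_1(N)$ and $H_2(N)$ be the sets of $h\in H$ for which $g'^{-1}hg$ lies in the $K_p$-double coset of $\diag(p^N,1,\dots,1)$ and of $t^N$, respectively. Then $H_1(N)$ has Haar measure $\ll p^{N(n/2-1)}$. If $H$ is not symplectic, $H_2(N)$ has measure $\ll p^{N(n-2)}$. If $H$ is symplectic, $H_2(N)$ has measure $\ll p^{Nn}$ and lies in $Ct^NC$ for a fixed compact $C\subset H$.
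\end{lem}

\begin{proof}
The group $H$ is reductive, since it preserves the fixed space of its unipotent radical. The irreducible constituents of $\h$ on $\bar\Q_p^n$ all have the same dimension $m$, since the sum of those of a given dimension is $H$-invariant and defined over $\Q_p$. So $m=n$ or $m\le n/2$.

We may assume that a maximal split torus of $H$ is diagonal. By the Cartan decomposition, $H$ is the union of the sets $Cy(p)C$, where $C$ is compact and $y$ runs over the cocharacters of this torus. Such a set has measure $\ll p^{d(y)}$, where $d(y)$ is the sum of the positive eigenvalues of $y$ on $\h$.

If $Cy(p)C$ meets $H_1(N)$ or $H_2(N)$, then $y=Ny_0+O(1)$ modulo scalars, where $y_0$ is a permutation of $(1,0,\dots,0)$ or of $(1,0,\dots,0,-1)$ respectively. This leaves boundedly many $y$. For large $N$ it also forces $y_0$ into the span of the cocharacters, and hence into $\h$. It remains to bound $d(y_0)$. If $m\le n/2$, then $\h$ is block diagonal with blocks of size $m$, and $d(y_0)$ is at most $m-1$ and $2(m-1)$ in the two cases. If $m=n$, then (R1) excludes the first case. In the second, $d(y_0)=n-2$ for $\mathfrak{so}_n$ and $d(y_0)=n$ for $\mathfrak{sp}_n$.
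\end{proof}

\begin{proof}[Proof of Proposition \ref{diffuse}(b)]
Let $\D$ consist of the $K_p$-fixed functions with compact support modulo $H$. If $F,F'\in\D$ are supported on $HgK_p$ and $Hg'K_p$, then for every Hecke kernel $\theta$,
\begin{equation}\label{coef}
\ip{\theta F,F'}=c_{g,g'}\int_H\theta(g'^{-1}hg)\ip{\rho(h)F(g),F'(g')}\,dh .
\end{equation}
Lemma \ref{count} gives $\ip{q_NF,F'}\ll p^{-N/2}$.

Suppose that two lattices contain a common sublattice, with both quotients cyclic of order $p^N$. Then their relative position is $t^i$ for some $0\le i\le N$, and the sublattice has index $p^{N-i}$ in their intersection. So there are at most $4p^{(N-i)(n-1)}$ choices for it. Hence $q_N^*q_N$ is supported on the double cosets of $1,t,\dots,t^N$, and is $O(p^{-i(n-1)})$ on that of $t^i$. By \eqref{coef},
\begin{equation}\label{growth}
\norm{q_NF}^2\ll\sum_{i=0}^Np^{-i(n-1)}\int_{H_2(i)}|\ip{\rho(h)F(g),F(g)}|\,dh .
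\end{equation}
If $H$ is not symplectic, this is bounded. If $H$ is symplectic and $\rho$ has no $\Sp_n$-fixed vector, it is $O(N^2)$ by (R2), since $F(g)$ is a smooth vector. In both cases Lemma \ref{criterion} applies.

There remains the case where $H$ is symplectic and $\rho$ is trivial on $\Sp_n$. Now \eqref{growth} gives $\norm{q_N^*F}=\norm{q_NF}\ll p^{N/2}$. Together with the decay of $\ip{q_NF',F}$, this shows that $p^{-N/2}q_N^*F\to0$ weakly. If there is an eigenvector with parameter $\alpha$, pairing with it gives $q_N(\alpha)=o(p^{N/2})$. By \eqref{gen}, $\max|\alpha_i|<p^{1/2}$, and by symmetry $\min|\alpha_i|>p^{-1/2}$. No ratio $\alpha_i/\alpha_j$ equals $p$, so the eigenvector generates an irreducible principal series, which is generic. Evaluation at a point of $G_p$ yields a non-zero $\Sp_n$-invariant functional on its smooth vectors. This contradicts (R3).
\end{proof}

\subsection{Equivariant maps}
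\begin{proof}[Proof of Proposition \ref{noeq}]
Suppose that the conclusion fails. Take a weak-$*$ limit of a suitable subsequence of the $m^j$ in the dual of $L^1(G,\tilde\nu;C(\Y))$. It is a $\Gamma_p$-equivariant map $g\mapsto m_g$ which is non-zero on an invariant set of positive measure. Restrict the Hecke system $(\HH,\pi,v)$ to this set, and normalize each $m_g$ to have mass $1$. For $x=\Gamma_p(g,b)\in\tilde X$ put $m_x=b^{-1}m_g$.

Write $\HH=\int^\oplus\HH_x$ over $\tilde X$, and form $\int^\oplus\HH_x\otimes L^2(\Y,m_x)$. By equivariance this space carries covariant actions of $G_p$ and $C_0(\tilde X\times\Y)$. With the vector $v\otimes1$ it is a Hecke system having the same measure as before.

The $G_p$-orbits in $\Y$ are locally closed \cite[\S6 and Appendix]{BZ}, so we can decompose this system over the space of orbits. Choose a component with non-zero singular measure, and replace its vector by one of its eigencomponents. The latter is obtained by applying a Hecke operator, so its measure is still singular. We now have an eigenvector $v$, with a non-zero singular measure $\mu$, in a system supported on one orbit in $\Y$.

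Let $H$ be the stabilizer of a point of this orbit. It is a proper Zariski closed subgroup, because the adjoint representation is irreducible. By the imprimitivity theorem our representation is induced from $H$. By Proposition \ref{diffuse}(b), $H$ lies in a maximal parabolic subgroup, which we may take to be the standard $P=MU$. So the representation is $\Ind_P^{G_p}\rho$. The action of $C_0(\tilde X)$ commutes with the system of imprimitivity, and hence comes from a $P$-covariant action $\pi_0$ on $\rho$. With $f=v(1)$ we have $\mu(\varphi)=\ip{\pi_0(\varphi)f,f}$ for $\varphi\in C_0(X)$.

By Proposition \ref{diffuse}(a), $f$ is fixed by $U$. By Lemma \ref{factor}(iii), it lies in a finite-dimensional space of $U$-fixed vectors stable under $s=\diag(p1_k,1_{n-k})$. Let $f_l$ be an orthonormal basis of this space, and put
$$
\lambda(\varphi)=\sum_l\ip{\pi_0(\varphi)f_l,f_l}.
$$
This is a finite measure on $\tilde X$ invariant under $U$ and $s$, and its image on $X$ dominates a positive multiple of $\mu$. We show that this image is a multiple of $dx$, which is a contradiction.

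For $\varphi\in C_c(X)$ let $\varphi_N$ be the average of $us^{nN}\varphi$ over $u\in U\cap K_p$. Then $\lambda(\varphi_N)=\lambda(\varphi)$. By the Howe--Moore theorem for $\SL_n(\Q_p)$ and strong approximation, $\varphi_N\to\int\varphi\,dx$ weakly in $L^2(\tilde X)$. The function $s^{nN}\varphi$ is fixed by the block lower triangular matrices in $K_p$. By the Iwahori factorization, all the $\varphi_N$ are fixed by the parahoric subgroup attached to $P$. They are also uniformly bounded, and equicontinuous under $G$. So the convergence is pointwise, and $\lambda(\varphi)=\lambda(\tilde X)\int\varphi\,dx$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-main}
Fix $a\in A\setminus\{1\}$. In this section $\nu$ is the saturation of a singular $a$-invariant Hecke probability measure. We will show that no such measure exists. The facts labelled (E) and (L) are recalled in Appendix \ref{app-ent}.

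\subsection{Hecke returns}
For $g\in G$ and $\xi\in\sln(\R)$ put
$$
\norm{\xi}_{g,N}=\max_{|j|\le N}\norm{\Ad(ga^j)^{-1}\xi}.
$$

\begin{lem}\label{returns}
There is $\kappa>0$ with the following property. Let $X'_N$ be the set of points $\Gamma g$ such that $\norm{\xi}_{g,N}>e^{\kappa N}$ for all non-zero $\xi\in\sln(\Z)$. Then $\nu(X'_N)\to1$.
\end{lem}

\begin{proof}
Let $V_N(g,r)$ be the $\Q_p$-span of the $\xi\in\sln(\Z)$ with $\norm{\xi}_{g,N}\le e^r$. The convex body defined by this inequality has volume $\ll e^{(n^2-1)r-cN}$, uniformly in $g$, for some $c=c(a)>0$. A symmetric convex body of small volume cannot contain $n^2-1$ independent lattice vectors. So for small $\kappa$ and large $N$, the subspace $V_N(g,r)$ is proper for all $r\le2\kappa N$.

For $\gamma\in\Gamma_p$, clearing denominators gives a constant $c_\gamma$ such that
$$
V_N(\gamma g,r-c_\gamma)\subset\Ad(\gamma)V_N(g,r)\subset V_N(\gamma g,r+c_\gamma).
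$$
The increasing family $V_N(\gamma g,\cdot)$ has fewer than $n^2$ jumps. Hence $V_N(\gamma g,r)=\Ad(\gamma)V_N(g,r)$ outside a set of $r$ of length at most $2n^2c_\gamma$.

Let $m_g^N$ be the average over $r\in[\kappa N,2\kappa N]$ of the point mass at $V_N(g,r)$, where the zero subspace contributes the zero measure. Then $\norm{m^N_{\gamma g}-\gamma m^N_g}\ll_\gamma1/N$, and $\norm{m_g^N}=1$ when $\Gamma g\notin X'_N$. Apply Proposition \ref{noeq}.
\end{proof}

\subsection{Relative entropy}
\begin{prop}\label{entropy}
If $\A$ is an $a$-invariant $\sigma$-algebra of Hecke-invariant Borel sets, then $h_\nu(a\mid\A)>0$.
\end{prop}

\begin{proof}
Suppose not, and let $\epsilon>0$. Choose a compact $\Omega\subset X$ with $\nu(\Omega)>1-\epsilon$, and a partition $\PP$ as in (E1). Then $H_\nu(\PP_N\mid\A)=o(N)$. Let $J$ be the set of $x\in\Omega\cap X'_N$, outside the null set of (E1), whose atom in $\PP_N$ has conditional probability at least $e^{-\epsilon N}$ at $x$, given $\A$. By Markov's inequality and Lemma \ref{returns}, $\nu(J)>1-2\epsilon$ for large $N$. The conditional probabilities are constant on Hecke orbits. So the intersection of $J$ with any Hecke orbit meets at most $e^{\epsilon N}$ atoms.

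View $\Gamma_p/\Gamma=G_p/K_p$ as the graph of homothety classes of lattices, in which $\Lambda$ and $\Lambda'$ are adjacent if $p\Lambda\subset\Lambda'\subset\Lambda$. Let $d$ be the graph distance and $o$ the base vertex. Put
$$
J_g=\{\gamma\Gamma:\Gamma\gamma^{-1}g\in J\},\qquad r=\frac{\kappa N}{4\log p}.
$$
Note that $J_{\gamma g}=\gamma J_g$. We claim that for large $N$ every ball of radius $r$ contains at most $e^{\epsilon N}$ vertices of $J_g$.

Otherwise two distinct such vertices $\gamma_1\Gamma$ and $\gamma_2\Gamma$ give points in the same atom. Put $g_1=\gamma_1^{-1}g$ and $\gamma=\gamma_2^{-1}\gamma_1$. By (E1) we can choose the representatives so that $\gamma g_1=g_1b$, with $a^{-j}ba^j$ in a fixed compact set for $|j|\le N$. Represent $\gamma$ by an integer matrix with $|\det\gamma|\le p^{2nr}$. Then $\xi=n\gamma-(\tr\gamma)1$ is a non-zero element of $\sln(\Z)$ with $\norm{\xi}_{g_1,N}\ll p^{2r}=e^{\kappa N/2}$. This contradicts $\Gamma g_1\in X'_N$, and proves the claim.

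We now use the standard passage from slow growth to amenability. Let $s=\epsilon N/r=4\epsilon\kappa^{-1}\log p$, and put
$$
\omega(d)=\max(e^{-sd}-e^{-\epsilon N},0),\qquad \beta_g=\sum_{y\in J_g}\omega(d(o,y))\,\delta_y .
$$
The function $\omega$ vanishes for $d\ge r$, and
$$
|\omega(d)-\omega(d')|\le(e^{s|d-d'|}-1)(\omega(d)+e^{-\epsilon N}).
$$
Applying the claim to the balls around $o$ and $\gamma^{-1}o$, we get
$$
\norm{\beta_{\gamma g}-\gamma\beta_g}\le(e^{s\,d(o,\gamma o)}-1)(\norm{\beta_g}+2).
$$
Divide $\beta_g$ by $\max(1,\norm{\beta_g})$, and replace each point mass at $bK_p$ by $bm_0$, where $m_0$ is a fixed $K_p$-invariant probability measure on $\Y$. The resulting measures $m_g$ satisfy $\norm{m_{\gamma g}-\gamma m_g}\ll_\gamma\epsilon$. For large $N$ they have mass at least $\frac12$ whenever $\Gamma g\in J$. Letting $\epsilon\to0$ contradicts Proposition \ref{noeq}.
\end{proof}

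\subsection{Unipotent invariance}
\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{limit}, $\mu$ is a Hecke measure. We prove that every $a$-invariant Hecke measure is a multiple of $dx$. Its absolutely continuous part is such a multiple, since $a$ is ergodic for $dx$. Its singular part is the restriction to a Hecke-invariant $dx$-null set, and so is an $a$-invariant Hecke measure. Suppose that this part is non-zero. Normalize it, and let $\nu$ be its saturation.

Let $[\nu_x]$ be the proportionality class of the leafwise measure of $\nu$ on the stable horospherical group $G^-$. For $\gamma\in\Gamma_p$, the measures $\tilde\nu$ and $\gamma^{-1}\tilde\nu$ define equivalent finite $a$-invariant measures on $(\Gamma\cap\gamma^{-1}\Gamma\gamma)\backslash G$. Their Radon--Nikodym derivative is $a$-invariant. By (L2), the map $x\mapsto[\nu_x]$ is therefore Hecke-invariant outside a null set. Define the closed subgroup
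$$
I_x=\{u\in G^-:[u\nu_x]=[\nu_x]\}.
$$

\emph{The group $I_x$ is non-trivial almost everywhere.} The set where it is trivial is Hecke-invariant and $a$-invariant. On this set $x\mapsto[\nu_x]$ is injective along $G^-$-orbits, by (L1). If the set had positive measure, then (E2) would contradict Proposition \ref{entropy} for the restricted measure.

\emph{Almost every ergodic component of $\nu$ is invariant under $I_x$.} This step is standard (compare \cite{KS,EKL}). Let $V_x$ be the smallest connected subgroup of $G^-$ containing $I_x$, so that $V_x/I_x$ is compact. By (L1), $I_{xa}=a^{-1}I_xa$. Since $\Ad(a)$ has positive eigenvalues, the groups $a^{-j}V_xa^j$ converge to a subgroup normalized by $a$. By Poincar\'e recurrence, $V_x$ itself is normalized by $a$. The diameter of $V_x/I_x$ tends to zero along the $a$-orbit, so recurrence also gives $I_x=V_x$. Write $u\nu_x=e^{\chi_x(u)}\nu_x$ for $u\in I_x$. If the character $\chi_x$ is non-zero, its norm tends to infinity along the orbit. So $\chi_x=0$ almost everywhere.

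Thus on almost every ergodic component $I_x$ is a fixed connected group $I$, and $\nu_x$ is left $I$-invariant. Since $I_{xu}=u^{-1}I_xu$ for $\nu_x$-almost every $u$, the measure $\nu_x$ is carried by the normalizer of $I$. As $I$ is unimodular, $\nu_x$ is also right $I$-invariant. Now (L2) and (L3) give the assertion.

\emph{Conclusion.} Choose a non-zero $\xi_x$ in the Lie algebra of $I_x$, as a Borel function of $I_x$. For $x=\Gamma g$, let $W_g$ be the smallest subspace of $\sln(\Q)$ whose real span contains $\Ad(g)\xi_x$. It is non-zero, and $W_{\gamma g}=\Ad(\gamma)W_g$ for $\gamma\in\Gamma_p$. By Proposition \ref{noeq}, $W_g=\sln(\Q)$ almost everywhere.

By Ratner's theorem \cite{Ra}, the orbit $x\exp(\R\xi_x)$ equidistributes in a closed orbit $\Gamma Lg$, where $L$ is connected and its Lie algebra contains $\Ad(g)\xi_x$. This Lie algebra is defined over $\Q$ \cite[Proposition 3.2]{Sh}, so it is $\sln(\R)$. Hence almost every ergodic component of $\nu$ is invariant under a flow for which almost all of its points equidistribute with respect to $dx$. Such a component equals $dx$. This contradicts the singularity of $\nu$.
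\end{proof}

Theorem \ref{que1} follows from what we have just proved and Lemma \ref{lift}.

\section{Proof of Theorem \ref{escape}}
\subsection{Approximate eigenfunctions in a cusp}
For $0<k<n$, let $X_k$ be the space of pairs $(x,\Lambda)$, where $x\in X$ and $\Lambda$ is a primitive sublattice of $x$ of rank $k$. It is the cover $P(\Z)\backslash G$ of $X$, where $P<\PGL_n$ is the stabilizer of $\Q^k$. Put
$$
\tau(x,\Lambda)=-\frac{\log\operatorname{covol}\Lambda}{k(n-k)}.
$$
We now let the prime $p$ vary, and indicate it by a subscript. The Hecke operators $h_N(\zeta_p)$ act on $L^2(X_k)$ by passing to sublattices of $x$ while keeping the span of $\Lambda$. Let $\lambda_{N,p}$ be their eigenvalues on the function $\phi$ of Theorem \ref{escape}. Given $R$, write $\norm{f}_s=\norm{e^{s(\tau-R)}f}_{L^2(X_k)}$.

\begin{lem}\label{carleman}
Let $\delta>0$ be small in terms of $n$, let $R$ be large in terms of $n$ and $\delta$, and let $0\le\sigma\le\delta$. There is no $f\in L^2(X_k)$ supported in $\{|\tau-R|\le R/2\}$ such that $\norm{f}_\sigma=1$ and
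\begin{equation}\label{approx}
\norm{(h_N(\zeta_p)-\lambda_{N,p})f}_\sigma\le e^{-R^{1/3}}\qquad(1\le N\le n,\ \ p\le4R^{1/\delta}).
\end{equation}
\end{lem}

\begin{proof}
Suppose that $f$ exists. Write $B\preceq1$ if $B\le R^C$ for large $R$, where $C$ depends on $n$ but \emph{not} on $\delta$. By Chebyshev's estimate and the pigeonhole principle, there is $L\in[R^{1/\delta},2R^{1/\delta}]$ such that the set $S$ of primes in $[L,L+\sqrt L]$ has at least $R^{1/(3\delta)}$ elements. Note that $p^\sigma\preceq1$ for $p\in S$.

Let $P_S=\prod_{p\in S}P(\Q_p)$, with left Haar measure. Let $\rho$ be its action by right translation on
$$
L^2\big(P(\Z[1/S])\backslash G\times P_S\big),
$$
divided by the square root of the modulus character so as to be unitary. The vectors fixed by $\prod_{p\in S}P(\Z_p)$ form $L^2(X_k)$, and the operators $h_N(\zeta_p)$ of Lemma \ref{factor} are the Hecke operators just described. Operators at different primes commute.

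Say that an element $Z$ of the Hecke algebra of $M(\Q_p)$ has \emph{degree} $d$ if $e^{s\tau}Ze^{-s\tau}=p^{sd}Z$ for all $s$. Suppose that we pass to a sublattice with index $p^i$ in $\Lambda$ and index $p^j$ in the quotient. After rescaling, $\tau$ drops by $\frac1n(\frac ik-\frac j{n-k})\log p$. So $h_N(z_p)$ has degree $\frac N{nk}$, and $e_j(w_p)$ has degree $-\frac j{n(n-k)}$. If each $Z_{p,d}$ has degree $d$, then $\sum p^{sd}Z_{p,d}$ is a normal operator. Applying it and its adjoint to $e^{s(\tau-R)}f$ gives
\begin{equation}\label{normal}
\Big\|\sum_{p,d}Z_{p,d}f\Big\|_s=\Big\|\sum_{p,d}p^{2sd}Z_{p,d}^*f\Big\|_s\qquad(s\in\R).
\end{equation}

We prove by induction on $N=1,\dots,n$ that
\begin{equation}\label{ind}
\max_{p\in S}\norm{h_N(z_p)f}_\sigma\preceq1,\qquad\sum_{p\in S}|\lambda_{N,p}|^2\preceq1 .
\end{equation}
Only the first bound is used inductively, and it is trivial for $N=0$. Put
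$$
Z_p=h_N(z_p)-\sum_j(-1)^j\lambda_{N-j,p}\,e_j(w_p)=\sum_{d\in\Sigma}Z_{p,d}.
$$
The terms have distinct degrees. These form a set $\Sigma\subset[-1,1]$ of size at most $n+1$, independent of $p$, and $Z_{p,0}=-\lambda_{N,p}$.

By Lemma \ref{factor}(i) and \eqref{approx}, $\norm{E_pZ_pf}_\sigma\le L^{O(1)}e^{-R^{1/3}}$. Also $(1-E_p)Z_pf=(1-E_p)h_N(z_p)f$. Lemma \ref{factor}(ii), applied to $e^{\sigma(\tau-R)}f$, and the induction hypothesis show that this vector has $\norm{\cdot}_\sigma\preceq1$. It is killed by $E_p$ and fixed by $E_{p'}$ for $p'\ne p$. These projections commute with $\tau$, so the vectors for different primes are orthogonal in the weighted norm. Thus
$$
\Big\|\sum_pc_pZ_pf\Big\|_\sigma\preceq1\qquad\text{whenever }\sum_p|c_p|^2\le1 .
$$

All the functions involved are supported in $\{|\tau-R|\le R\}$. There the norms $\norm{\cdot}_s$ with $|s-\sigma|\le1/R$ are uniformly equivalent. By \eqref{normal}, the function
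$$
\Phi(s)=\sum_{p,d}\bar c_p\,p^{2sd}Z_{p,d}^*f
$$
therefore satisfies $\norm{\Phi(s)}_\sigma\preceq1$ for all such $s$. Let $\eta=1/(nR)$, and let $\mathsf T$ denote translation of $s$ by $\eta$. For $d_0\in\Sigma$ and $L'\in[L,L+\sqrt L]$, apply $\prod_{d'\ne d_0}(\mathsf T-L'^{\,2\eta d'})$ to $\Phi$ and evaluate at $\sigma$. This operator has bounded coefficients, so
\begin{equation}\label{diff}
\Big\|\sum_{p,d}\bar c_p\,p^{2\sigma d}\prod_{d'\in\Sigma\setminus\{d_0\}}\big(p^{2\eta d}-L'^{\,2\eta d'}\big)\,Z_{p,d}^*f\Big\|_\sigma\preceq1 .
\end{equation}

First let $c$ be supported on one prime $p$, and take $L'=p$. Only the term $d=d_0$ survives, and its product has size $\gg R^{-n}$. Hence $\norm{Z_{p,d}^*f}_\sigma\preceq1$ for all $p$ and $d$. By \eqref{normal} this gives the first bound in \eqref{ind}.

Next take any $c$, with $d_0=0$ and $L'=L$. Each term with $d\ne0$ contains the factor $p^{2\eta d}-L^{2\eta d}\ll L^{-1/2}$. Since $\sum|c_p|\ll L^{1/4}$, these terms contribute $\preceq1$ to \eqref{diff}. For $d=0$ the product is independent of $p$ and has size $\gg R^{-n}$. So $|\sum_pc_p\lambda_{N,p}|\preceq1$, and the second bound follows by duality.

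Finally, $e_n=1$ is a polynomial in $h_1,\dots,h_n$ without constant term. Hence $\max_{1\le N\le n}|\lambda_{N,p}|\gg_n1$ for every $p$. Now \eqref{ind} gives $R^{1/(3\delta)}\le|S|\preceq1$, which is false when $\delta$ is small in terms of $n$.
\end{proof}

\subsection{Localization}
We use a height function of the kind introduced in \cite{EMM}. Let $\mathrm{ht}(x)$ be the maximum of $\tau(x,\Lambda)$ over all primitive $\Lambda$ of ranks $1,\dots,n-1$. For $R>0$ put
$$
\Omega_\theta=\{(x,\Lambda)\in X_k:\ \tau(x,\Lambda)\ge(1-\theta)R,\ \ \mathrm{ht}(x)\le(1+\theta)R\}.
$$

\begin{lem}\label{inject}
If $0<\theta\le n^{-2}$, the projection $\Omega_\theta\to X$ is injective.
\end{lem}

\begin{proof}
Suppose that $(x,\Lambda)$ and $(x,\Lambda')$ are distinct points of $\Omega_\theta$. Then $\Lambda\cap\Lambda'$ and $\Lambda+\Lambda'$ have ranks $k-j$ and $k+j$ with $j\ge1$. The product of their covolumes is at most that of $\Lambda$ and $\Lambda'$ \cite[Lemma 5.6]{EMM}. Therefore $k(n-k)(1-\theta)\le(k(n-k)-j^2)(1+\theta)$. This gives $j^2\le2\theta k(n-k)\le\frac12$, a contradiction.
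\end{proof}

\begin{proof}[Proof of Theorem \ref{escape}]
Let $m(r)=\int_{\{\mathrm{ht}\ge r\}}|\phi|^2dx$ for $r\ge0$. By Minkowski's theorem, a lattice of height at least $r$ has a non-zero vector of length $\ll e^{-r}$. By Siegel's mean value formula such lattices have measure $\ll e^{-nr}$. H\"older's inequality gives $m(r)\ll_\phi e^{-(1-2/q)r}$.

Fix $\delta<1-2/q$ as in Lemma \ref{carleman}, and put $\Psi(r)=\delta r-\sqrt r$. We may assume $m(0)>0$. Then $m(r)e^{\Psi(r)}$ attains a positive maximum over the integers $r\ge0$, say at $R$. It suffices to bound $R$ in terms of $n$ and $\delta$. Indeed, this gives $m(r)\ll_{n,\delta}e^{-\delta r/2}$, while $\mathrm{ht}\ge\frac1{n-1}\log\frac1\epsilon$ on $X(\epsilon)$.

Suppose that $R$ is large, and let $2\sigma=\Psi'(R)\in[\delta/2,\delta]$. By maximality, for all integers $r\ge0$,
\begin{equation}\label{convex}
m(r)e^{2\sigma(r-R)}\le m(R)\exp\Big(-\frac{(\sqrt r-\sqrt R)^2}{2\sqrt R}\Big).
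\end{equation}
In particular $m(R+1)\le e^{-\delta/2}m(R)$. So for some $k$, the lattices whose height lies in $[R,R+1)$ and is attained in rank $k$ carry mass $\gg m(R)$. Let $\theta=1/(3n^2)$, and put $f=1_{\Omega_{2\theta}}\phi$ on $X_k$. Then $f\in L^2(X_k)$ by Lemma \ref{inject}, and $\norm{f}_\sigma^2\gg m(R)$.

Let $N\le n$ and $p\le4R^{1/\delta}$. Passing to a sublattice of index $p^N$ changes $\tau$ and $\mathrm{ht}$ by $O_\delta(\log R)$. Since $\phi$ is an eigenfunction, we have pointwise
$$
|(h_N(\zeta_p)-\lambda_{N,p})f|\le h_N(\zeta_p)\big(1_B|\phi|\big),\qquad B=\Omega_{3\theta}\setminus\Omega_\theta .
$$
At a point of $B$, let $r$ be the integer part of $\tau$ if $\tau<(1-\theta)R$, and the integer part of $\mathrm{ht}$ otherwise. In both cases $\tau<r+1$, $\mathrm{ht}\ge r$, $0\le r\le2R$ and $|r-R|\ge\theta R-1$. Summing over $r$, Lemma \ref{inject} and \eqref{convex} give
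$$
\norm{1_B\phi}_\sigma^2\ll m(R)\,Re^{-c\sqrt R}
$$
for some $c=c(n)>0$. The operator $h_N(\zeta_p)$ has norm $R^{O(1/\delta)}$ for $\norm{\cdot}_\sigma$. Hence $f/\norm{f}_\sigma$ satisfies \eqref{approx}, contradicting Lemma \ref{carleman}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{que2}]
Cusp forms are bounded. By the description of the residual spectrum \cite{MW1}, any other Hecke--Maass form is built from a cusp form on $\GL_d$ for a proper divisor $d$ of $n$. Its cuspidal exponent has real part $-\rho_P/d$, where $P$ has type $(d,\dots,d)$ and $\rho_P$ is the half sum of its roots. So on Siegel sets it is $O(e^{(1-1/d)\rho_P})$, up to logarithmic factors \cite[Lemma I.4.1]{MW2}. In all cases the form lies in $L^q$ for $q=2+2/n$. By Theorem \ref{escape} every limit of $|\phi_i|^2dy$ has mass $1$, and by Theorem \ref{que1} it equals $dy$.
\end{proof}

\section{Adjustments for division algebras}
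\begin{proof}[Proof of Theorem \ref{division}]
Since $D$ splits over $\R$, Eichler's theorems show that the maximal order $\OO$ has class number one and contains a unit of reduced norm $-1$. Identify $\OO\otimes\Z_p$ with $M_n(\Z_p)$, and put
$$
\Gamma=\OO^\times/\{\pm1\},\qquad\Gamma_p=\OO[\tfrac1p]^\times/\Z[\tfrac1p]^\times .
$$
Then $\OO^1\backslash\SL_n(\R)=\Gamma\backslash G=\tilde X/K_p$ and $\Gamma_p/\Gamma=G_p/K_p$, as before. Strong approximation holds for the norm one group of $D$, so Section \ref{sec-spec} is unchanged.

In Section \ref{sec-main}, replace $\sln(\Z)$ and $\sln(\Q)$ by the elements of reduced trace zero in $\OO$ and $D$. Replace integer matrices by elements of $\OO$, and determinants by reduced norms. The arguments there and in the appendices use nothing else about the lattice. The quotient is compact, so every limit has mass $1$.
\end{proof}

\appendix
\section{Entropy and leafwise measures}\label{app-ent}
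Our reference is \cite[\S\S6--7]{EL}. Let $\nu$ be an $a$-invariant probability measure on $X$, and put
$$
G^-=\{u\in G:a^{-j}ua^j\to1\text{ as }j\to+\infty\}.
$$
For a partition $\PP$ put $\PP_N=\bigvee_{|j|\le N}\PP a^j$. For an $a$-invariant $\sigma$-algebra $\A$, the relative entropy $h_\nu(a\mid\A)$ is the supremum of $\lim_N\frac1{2N+1}H_\nu(\PP_N\mid\A)$ over countable partitions of finite entropy.

\begin{enumerate}[(E1)]
\item For each compact $\Omega\subset X$ there are a countable partition $\PP$ of finite entropy and a compact $C\subset G$ with the following property. Outside a null set, if $x,x'\in\Omega$ lie in the same atom of $\PP_N$, then $x'=xb$ with $a^{-j}ba^j\in C$ for all $|j|\le N$.
\item Let $\A$ be $a$-invariant and generated by a Borel map to a standard Borel space. If this map is injective on the intersection of each $G^-$-orbit with a fixed conull set, then $h_\nu(a\mid\A)=0$.
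\end{enumerate}

The first statement is \cite[(7.51)]{EL}, in the form used in \cite[Lemma 4.3]{ST}. For the second we may assume $\nu$ ergodic, since relative entropy is the average of its values on the ergodic components. By \cite[Proposition 7.44]{EL} there is a generator $\PP$ of finite entropy such that the atoms of $\PP^+=\bigvee_{j\ge1}\PP a^{-j}$ lie in $G^-$-orbits, modulo a null set. Then $\PP^+\vee\A$ separates points almost everywhere, so $h_\nu(a\mid\A)=H_\nu(\PP\mid\PP^+\vee\A)=0$.

The leafwise measure $\nu_x$ is a Radon measure on $G^-$, defined up to a scalar for almost every $x$, which describes $\nu$ along $u\mapsto xu$. It has the following properties.

\begin{enumerate}[(L1)]
\item On a conull set, $[\nu_{xu}]=[u^{-1}\nu_x]$ for $u\in G^-$, and $[\nu_{xa}]=[a^{-1}\nu_xa]$.
\item The class $[\nu_x]$ is almost everywhere unchanged if $\nu$ is lifted to a finite cover, multiplied by a positive $a$-invariant density, or replaced by the ergodic component of $x$.
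\item If almost every $\nu_x$ is right invariant under a fixed connected subgroup $I<G^-$, then $\nu$ is $I$-invariant.
\end{enumerate}

\section{The microlocal lift}
We need the lift of Shnirelman, Zelditch and Colin de Verdi\`ere in a form that keeps track of the Hecke action. For eigenfunctions of all the invariant differential operators one can use \cite{SV2,Sil} instead.

\begin{lem}\label{lift}
Let $\phi_i$ be as in Theorem \ref{que1}, viewed as functions on $X$. Every weak-$*$ limit of $|\phi_i|^2dx$ is an integral of Hecke measures, each invariant under a conjugate of an element of $A\setminus\{1\}$.
\end{lem}

\begin{proof}
Write $\sln(\R)=\mathfrak{so}_n\oplus\mathfrak p$, and let $Z_l$ be an orthonormal basis of $\mathfrak p$. The Casimir operator $\mathcal C$ is $\sum Z_l^2$ plus an element of the enveloping algebra of $\mathfrak{so}_n$. We have $\mathcal C\phi_i=-r_i^2\phi_i$ with $r_i\to\infty$. Put $D_{l,i}=Z_l/(\sqrt{-1}\,r_i)$.

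Let $\psi_i$ be obtained by applying a fixed monomial in the $D_{l,i}$ to $\phi_i$. It has Casimir eigenvalue $-r_i^2$, and its $\SO(n)$-types lie in a fixed finite set. So $\sum_l\norm{Z_l\psi_i}^2=(r_i^2+O(1))\norm{\psi_i}^2$. By induction on the degree, $\norm{\psi_i}$ is bounded.

In the ultrapower of Lemma \ref{limit}, consider the span of the classes of $\varphi\cdot b\psi_i$, with $\varphi\in C_c^\infty(\tilde X)$ and $b\in G_p$. On it the $D_{l,i}$ define symmetric operators $\xi_l$. They commute with $G_p$. They also commute with each other and with multiplication by functions, since these commutators are $O(1/r_i)$. Moreover $\sum\xi_l^2=1$. So the $\xi_l$ extend to commuting bounded self-adjoint operators on the closure $\HH$ of this span.

With $v$ the projection of $(\phi_i)$ to $\HH$, we obtain a Hecke system whose measure is the given limit. Decompose it over the joint spectrum of the $\xi_l$, a subset of the unit sphere in $\mathfrak p$. This writes the limit as $\int\mu_\xi\,d\omega(\xi)$, with Hecke measures $\mu_\xi$.

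For $\varphi\in C_c^\infty(X)$ we have $\ip{[\mathcal C,\varphi]\psi_i,\phi_i}=0$. Dividing by $2\sqrt{-1}\,r_i$ and passing to the limit gives
$$
\int F(\xi)\,\mu_\xi\Big(\sum_l\xi_lZ_l\varphi\Big)\,d\omega(\xi)=0
$$
for every monomial $F$. Hence almost every $\mu_\xi$ is invariant under $\exp(\R\xi)$. Finally, $\exp\xi$ is conjugate to an element of $A\setminus\{1\}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS}
N. Anantharaman, L. Silberman,
{\it A Haar component for quantum limits on locally symmetric spaces},
Israel J. Math. 195 (2013), 393--447.

\bibitem{BZ}
I. N. Bernstein, A. V. Zelevinsky,
{\it Representations of the group $\GL(n,F)$, where $F$ is a non-archimedean local field},
Russian Math. Surveys 31:3 (1976), 1--68.

\bibitem{BrL}
J. Bourgain, E. Lindenstrauss,
{\it Entropy of quantum limits},
Comm. Math. Phys. 233 (2003), 153--171.

\bibitem{BL}
S. Brooks, E. Lindenstrauss,
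{\it Joint quasimodes, positive entropy, and quantum unique ergodicity},
Invent. Math. 198 (2014), 219--259.

\bibitem{EKL}
M. Einsiedler, A. Katok, E. Lindenstrauss,
{\it Invariant measures and the set of exceptions to Littlewood's conjecture},
Ann. of Math. 164 (2006), 513--560.

\bibitem{EL}
M. Einsiedler, E. Lindenstrauss,
{\it Diagonal actions on locally homogeneous spaces},
Clay Math. Proc. 10, Amer. Math. Soc., 2010, 155--241.

\bibitem{EMM}
A. Eskin, G. Margulis, S. Mozes,
{\it Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture},
Ann. of Math. 147 (1998), 93--141.

\bibitem{dFS}
A. de Faveri, Z. Shem-Tov,
{\it Mass equidistribution for lifts on hyperbolic $4$-manifolds},
arXiv:2603.01817.

\bibitem{Gr}
V. A. Gritsenko,
{\it Parabolic extensions of the Hecke ring of the general linear group},
J. Soviet Math. 43 (1988), 2533--2540.

\bibitem{HR}
M. Heumos, S. Rallis,
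{\it Symplectic-Whittaker models for $\GL_n$},
Pacific J. Math. 146 (1990), 247--279.

\bibitem{KS}
A. Katok, R. Spatzier,
{\it Invariant measures for higher-rank hyperbolic abelian actions},
Ergodic Theory Dynam. Systems 16 (1996), 751--778.

\bibitem{Ka}
N. Katz,
{\it Exponential sums and differential equations},
Ann. of Math. Studies 124, Princeton Univ. Press, 1990.

\bibitem{Lin}
E. Lindenstrauss,
{\it Invariant measures and arithmetic quantum unique ergodicity},
Ann. of Math. 163 (2006), 165--219.

\bibitem{M}
I. G. Macdonald,
{\it Symmetric functions and Hall polynomials},
2nd ed., Oxford Univ. Press, 1995.

\bibitem{MW1}
C. M{\oe}glin, J.-L. Waldspurger,
{\it Le spectre r\'esiduel de $\GL(n)$},
Ann. Sci. \'Ecole Norm. Sup. 22 (1989), 605--674.

\bibitem{MW2}
C. M{\oe}glin, J.-L. Waldspurger,
{\it Spectral decomposition and Eisenstein series},
Cambridge Univ. Press, 1995.

\bibitem{Oh}
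H. Oh,
{\it Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants},
Duke Math. J. 113 (2002), 133--192.

\bibitem{Ra}
M. Ratner,
{\it Raghunathan's topological conjecture and distributions of unipotent flows},
Duke Math. J. 63 (1991), 235--280.

\bibitem{RS}
Z. Rudnick, P. Sarnak,
{\it The behaviour of eigenstates of arithmetic hyperbolic manifolds},
Comm. Math. Phys. 161 (1994), 195--213.

\bibitem{Ru}
D. Rudolph,
{\it $\times2$ and $\times3$ invariant measures and entropy},
Ergodic Theory Dynam. Systems 10 (1990), 395--406.

\bibitem{Sh}
N. Shah,
{\it Uniformly distributed orbits of certain flows on homogeneous spaces},
Math. Ann. 289 (1991), 315--334.

\bibitem{ST}
Z. Shem-Tov,
{\it Positive entropy using Hecke operators at a single place},
arXiv:2002.08057.

\bibitem{STS}
Z. Shem-Tov, L. Silberman,
{\it Arithmetic quantum unique ergodicity for products of hyperbolic $2$- and $3$-spaces},
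arXiv:2206.05955.

\bibitem{Sil}
L. Silberman,
{\it Quantum unique ergodicity on locally symmetric spaces: the degenerate lift},
Canad. Math. Bull. 58 (2015), 632--650.

\bibitem{SV2}
L. Silberman, A. Venkatesh,
{\it On quantum unique ergodicity for locally symmetric spaces},
Geom. Funct. Anal. 17 (2007), 960--998.

\bibitem{SV}
L. Silberman, A. Venkatesh,
{\it Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions on division algebras},
Contemp. Math. 739, Amer. Math. Soc., 2019, 171--197.

\bibitem{Sound}
K. Soundararajan,
{\it Quantum unique ergodicity for $\SL_2(\Z)\backslash\mathbb H$},
Ann. of Math. 172 (2010), 1529--1538.

\bibitem{Zi}
R. Zimmer,
{\it Ergodic theory and semisimple groups},
Birkh\"auser, 1984.

\end{thebibliography}
\end{document}
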